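\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\mm}{\mathfrak m}
\newcommand{\br}[1]{\langle #1\rangle}

\title[Kauffman bracket and the topological slice genus]{Kauffman Bracket of Links in Connected Sums of $S^1\times S^2$: A Bound on the Topological Slice Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

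\begin{abstract}
We prove that the order of the Kauffman bracket at a primitive eighth root of unity bounds the Euler characteristic of every locally flat surface spanning a link in $\#^g(S^1\times S^2)$. Carrega and Martelli had established this bound for ribbon surfaces. We remove their hypothesis by comparing handle slidings in the Temperley--Lieb box, which degenerate at this root of unity to Wirtinger relations in the supergroup $OSp(1|2)$. We also treat coloured graphs, and we exhibit links whose topological slice genus is determined by the bracket and is arbitrarily larger than the signature bound.
\end{abstract}

\maketitle

\section{Introduction}

Skein modules, due to Przytycki \cite{Pr1} and Turaev \cite{Tu}, carry the polynomial invariants of links from $S^3$ to other $3$-manifolds. Few results connect them with the surfaces that links bound in dimension four. This paper concerns one such connection.

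Let $M$ be an oriented $3$-manifold and $A$ a unit in a commutative ring $R$. The {\bf Kauffman bracket skein module} $\mathcal S_{2,\infty}(M;R,A)$ is spanned by the isotopy classes of framed links in $M$, subject to
$$L_+=AL_0+A^{-1}L_\infty,\qquad L\sqcup\bigcirc=\delta L,\qquad\text{where }\delta=-A^2-A^{-2}.$$
For $g\geq0$ put $M_g=\#^g(S^1\times S^2)$ and $V_g=\natural^g(S^1\times D^3)$, so that $M_g=\partial V_g$, $M_0=S^3$ and $V_0=D^4$. The module $\mathcal S_{2,\infty}(M_g;\mathbb Q(A),A)$ has the empty link as a basis \cite{HP,Pr2}. The coordinate $\br L\in\mathbb Q(A)$ of a link $L$ is its {\bf Kauffman bracket}.

Let $\OO$ be the local ring of $\C(A)$ at $A=e^{-\pi i/4}$. Its maximal ideal is generated by $\delta$, and we write $\ord$ for its valuation. The number $\ord\br L$ does not depend on the framing, and it can be negative when $g>0$.

The bracket is also defined for a framed trivalent graph $\Gamma$ whose edges carry admissible colours. The edges of odd colour form the {\bf odd sublink} of $\Gamma$. A vertex with colours $a,b,c$ is {\bf red} if at least two of the integers $\frac{a+b-c}2$, $\frac{b+c-a}2$, $\frac{c+a-b}2$ are odd. Eisermann proved the first part of the following theorem for $g=0$, and Carrega and Martelli proved the rest.

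\begin{theorem}\cite{Ei,CM}\label{ribbon}
\begin{enumerate}
\item If a link $L\subset M_g$ bounds a ribbon surface $F$, then $\ord\br L\geq\chi(F)$.
\item If a coloured graph $\Gamma\subset M_g$ has $r$ red vertices and its odd sublink bounds a ribbon surface $F$, then $\ord\br\Gamma\geq\chi(F)-\frac r2$.
\end{enumerate}
\end{theorem}

In particular, a pole of the bracket of a knot in $M_g$ bounds its ribbon genus from below. Both proofs depend on the ribbon hypothesis. Eisermann argues by induction on ribbon singularities. Carrega and Martelli place $F$ in a shadow, and they show that this is impossible for general surfaces. Both papers leave open whether the bracket constrains surfaces that are not ribbon. If Theorem \ref{ribbon} failed for such a surface, the bracket would separate the slice Euler characteristic from the ribbon one. For recent work on Eisermann's theorem see \cite{FMZ,PSYG}, and for the slice and ribbon genera of links see \cite{DHJM}.

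In this paper we settle the question. By a {\bf spanning surface} we mean a compact surface without closed components that is properly and locally flatly embedded in $V_g$. It may be disconnected or non-orientable. We prove that \emph{both parts of Theorem \ref{ribbon} hold for every spanning surface} (Theorem \ref{main}). Thus the bracket gives a lower bound for the topological slice genus. This bound can be sharp when the signature and nullity bounds are off by an arbitrarily large amount (Proposition \ref{example}).

One step of the method resembles the work of Bakshi and Przytycki on connected sums of handlebodies \cite{BP}. They expand handle slidings along a compressing disc in the Temperley--Lieb box, and obtain a new relation by comparing two different slidings. We compare two slidings around the strands of a bridge decomposition. Modulo $\delta$, the comparison becomes the Wirtinger relation for representations of the link group in $OSp(1|2)$. The representations that extend over the complement of $F$ are cut out by a controlled number of anticommuting equations, and each pair of equations costs at most one power of $\delta$.

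\section{Preliminaries}

This section collects the known results that we need and introduces the representations used later.

Let $TL_m$ be the Temperley--Lieb algebra over $\C(A)$, with generators $e_j$. The braid group $Br_m$ maps to it by $\sigma_j=A+A^{-1}e_j$. Let $f_n$ be the Jones--Wenzl idempotent and $\Delta_n$ its closure, so that $\Delta_0=1$, $\Delta_1=\delta$ and $\Delta_{n+1}=\delta\Delta_n-\Delta_{n-1}$. Then $\ord\Delta_n=1$ for odd $n$, and $\Delta_{2j}\equiv(-1)^j$ modulo $\delta$.

\begin{theorem}\cite[Chapter 13]{Li}\label{tl}
\begin{enumerate}
\item $f_{n+1}=f_n-\frac{\Delta_{n-1}}{\Delta_n}f_ne_nf_n$, and every braid multiplies $f_n$ by a power of $A$.
\item A circle around $2j$ parallel strands equals $\lambda_j=-A^{4j+2}-A^{-4j-2}$ times the identity, plus diagrams with fewer through strands. It multiplies $f_{2j}$ by $\lambda_j$.
\end{enumerate}
\end{theorem}

Note that $\lambda_j/\delta$ lies in $\OO$ and is congruent to $(-1)^j(2j+1)$ modulo $\delta$.

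\begin{theorem}\label{top}
\begin{enumerate}
\item \cite{Ot,BS}, \cite[\S2.1]{MZ}. Every bridge sphere of an unlink is a perturbation of the standard one. Perturbations on the same component give equivalent bridge spheres.
\item \cite[\S9.3]{FQ}. A locally flat proper surface in a $4$-manifold has a tubular neighbourhood that is a vector bundle. It can be chosen to extend a given smooth one near the boundary.
\end{enumerate}
\end{theorem}

Let $B=B_0\oplus B_1$ be a non-zero quotient of a finitely generated complex Grassmann algebra, with maximal ideal $\mm$. All ideals and homomorphisms of such algebras are assumed to respect parity. On column vectors $p=(z,x,y)$ with $z\in B_0$ and $x,y\in B_1$, consider the symmetric form
$$\br{p,p'}=zz'-i(yx'+y'x).$$
These vectors are acted on by the matrices $h=\left(\begin{smallmatrix}a&\alpha\\ \gamma&D\end{smallmatrix}\right)$ in which the scalar $a$ and the $2\times2$ block $D$ are even, while $\alpha$ and $\gamma$ are odd. The adjoint for the form is the anti-involution
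$$h^*=\begin{pmatrix}a&\gamma^T\Omega\\-\Omega^{-1}\alpha^T&\Omega^{-1}D^T\Omega\end{pmatrix},\qquad\Omega=\begin{pmatrix}0&i\\-i&0\end{pmatrix}.$$
Let $G(B)\subset OSp(1|2)(B)$ be the group of those $h$ with $h^*h=1$ that are congruent modulo $\mm$ to $\operatorname{diag}(1,\varepsilon,\varepsilon)$, where $\varepsilon=\varepsilon(h)=\pm1$. It preserves the set
$$\mathbb S(B)=\{p:\br{p,p}=1,\ z\equiv1\bmod\mm\}=\{(1+iyx,x,y):x,y\in B_1\}.$$
For $p\in\mathbb S(B)$, the {\bf reflection} $r_p=2pp^T\operatorname{diag}(1,\Omega)-1$ sends $p'$ to $2\br{p,p'}p-p'$. It is an involution in $G(B)$ with $\varepsilon=-1$, and $hr_ph^{-1}=r_{hp}$. Its first column $(2z^2-1,2x,2y)$ determines $p$.

\begin{definition}
A {\bf $B$-colouring} of a link, a surface or a punctured plane is a homomorphism from the fundamental group of its complement to $G(B)$ that sends every meridian to a reflection.
\end{definition}

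\begin{lemma}\label{small}
Let $J\subset\mm$ be an ideal with $\mm J=0$. Then $G(B)\to G(B/J)$ is onto, with abelian kernel $(\C^3\otimes J_0)\oplus(\C^2\otimes J_1)$. Conjugation by $h$ is trivial on the first summand and is multiplication by $\varepsilon(h)$ on the second.
\end{lemma}

\begin{proof}
If $h$ is any lift of an element of $G(B/J)$, then $h^*h=1+n$, where $n=n^*$ has entries in $J$. Hence $h(1-n/2)$ is a lift in $G(B)$. The kernel consists of the matrices $1+n$ with entries of $n$ in $J$ and $n^*=-n$. For these, $a=0$, $D\in\mathfrak{sl}_2\otimes J_0$, and $\gamma$ is arbitrary and determines $\alpha$. Since $\mm J=0$, conjugation depends only on $h$ modulo $\mm$.
\end{proof}

\section{Handle Sliding Relations in the Temperley--Lieb Box}

Consider a box with strands $1,\dots,m$ and one auxiliary strand, numbered $0$. Put $T_j=\sigma_{j-1}\cdots\sigma_1$, with $T_1=1$. Sliding the auxiliary strand once around the $j$-th strand gives
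\begin{equation}\label{slide}
S_j=T_j\sigma_0^2T_j^{-1}=A^2+(1-A^{-4})\,T_je_0T_j^{-1}.
\end{equation}
For $j=1$ this is the element $w(Id_2)$ of \cite{BP}. Up to framing, $S_1\cdots S_m$ is the sliding of an outer arc considered there.

If strands $1$ and $2$ are joined by a cup, the curve around them bounds a compressing disc in the complement of the cup. The sliding relation along this disc is
\begin{equation}\label{disc}
S_1S_2e_1=\sigma_0\sigma_1^2\sigma_0e_1=e_1.
\end{equation}
There are two ways to slide around strand $2$, since the auxiliary strand can pass over or under strand $1$. We compare them. We have $\sigma_1^{\pm1}e_0\sigma_1^{\mp1}=e_0+e_1+A^{\pm2}e_0e_1+A^{\mp2}e_1e_0$, and therefore
\begin{equation}\label{compare}
\sigma_1e_0\sigma_1^{-1}+\sigma_1^{-1}e_0\sigma_1=2e_0+2e_1-\delta(e_0e_1+e_1e_0).
\end{equation}

We read these relations in the spin representation of $TL_m$, written with fermions (see \cite{PS}). Put $q=-A^2$, so that $\delta=q+q^{-1}$ and $q\equiv i$ modulo $\delta$. Let $\mathcal E_m$ be the exterior algebra over $\C(A)$ on $\xi_1,\dots,\xi_m$. Let $c_j^*$ be multiplication by $\xi_j$, let $c_j=\partial/\partial\xi_j$, and put $n_j=c_j^*c_j$. Ordered monomials identify $\mathcal E_m$ with $\mathcal E_1^{\otimes m}$.

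To a cup we assign the vector $q\xi_1+\xi_2$. To a cap we assign the functional with values $0,1,q^{-1},0$ on $1,\xi_1,\xi_2,\xi_1\xi_2$. These satisfy the zigzag identities and give a circle the value $\delta$. So they evaluate all tangles, and
$$e_j=c_j^*c_{j+1}+c_{j+1}^*c_j+qn_j+q^{-1}n_{j+1}-\delta n_jn_{j+1}.$$
Let $\mathcal C_b$ be the tangle of $b$ adjacent cups, $v_b\in\mathcal E_{2b}$ its vector, and $w_b$ the functional of $b$ adjacent caps. The plat closure of $\beta\in Br_{2b}$ has bracket $w_b(\beta v_b)$.

Define $\theta_j=\delta c_j$, $\theta_j^*=c_j^*$ and $N_j=\theta_j^*\theta_j$. Let $W_m$ be the $\OO$-algebra generated by the $\theta_j$ and $\theta_j^*$. These generators anticommute, except that $\theta_j\theta_j^*+\theta_j^*\theta_j=\delta$, and their ordered monomials form an $\OO$-basis. Hence $R_m=W_m/\delta W_m$ is a Grassmann algebra on $2m$ generators. The element $e_j$ is not in $W_m$, but
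\begin{equation}\label{deltae}
\delta e_j=\theta_j^*\theta_{j+1}+\theta_{j+1}^*\theta_j+qN_j+q^{-1}N_{j+1}-N_jN_{j+1}\in W_m.
\end{equation}

Now adjoin $\xi_0$ for the auxiliary strand. Every operator is uniquely of the form $a+c_0^*x+yc_0+n_0a'$, where $a,x,y,a'$ involve only the indices $j\geq1$. For $e_0$ we have $x=c_1$ and $y=c_1^*$. Thus, up to scalars, the coefficients $x$ and $y$ of the sliding $S_j$ are
$$x_j=T_j\theta_1T_j^{-1},\qquad y_j=T_j\theta_1^*T_j^{-1}.$$

Let $\psi$ stand for either letter $x$ or $y$. Write \eqref{disc} as $S_2e_1=S_1^{-1}e_1$, where $S_1^{-1}=A^{-2}+(1-A^4)e_0$. Taking coefficients in this relation and in \eqref{compare} gives the first two equations below. The third is the conjugate of the second by $\sigma_1$.
\begin{align}
(\psi_2+A^4\psi_1)e_1&=0,\label{r1}\\
\psi_2+\sigma_1^{-1}\psi_1\sigma_1&=2\psi_1-\delta(\psi_1e_1+e_1\psi_1),\label{r2}\\
\sigma_1\psi_2\sigma_1^{-1}+\psi_1&=2\psi_2-\delta(\psi_2e_1+e_1\psi_2).\label{r3}
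\end{align}
Evaluating both sides on $1,\xi_1,\xi_2,\xi_1\xi_2$ also gives
\begin{equation}\label{r4}
y_2=(N_1-q^{-1})\theta_2^*,\qquad\sigma_1^{-1}x_1\sigma_1=(N_1-q^{-1})\theta_2.
\end{equation}

\begin{proposition}\label{artin}
\begin{enumerate}
\item Conjugation by braids preserves $W_m$. The elements $x_j,y_j$ lie in $W_j$, and for $1\leq j\leq m$ their images are free odd generators of $R_m$.
\item Let $p_j=(1+iy_jx_j,x_j,y_j)\in\mathbb S(R_m)$. In $R_m$ we have $\delta e_j=1-\br{p_j,p_{j+1}}$. Conjugation by $\sigma_j$ sends $p_j$ to $p_{j+1}$, sends $p_{j+1}$ to $r_{p_{j+1}}p_j$, and fixes the other $p_k$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{deltae}, \eqref{r2} and \eqref{r4}, the elements $x_2$ and $y_2$ lie in $W_2$. Since $(N_1-q)(N_1-q^{-1})=1$, the same equations show that $W_2$ is generated by $x_1,y_1,x_2,y_2$ and $\delta e_1$. By \eqref{r2} and \eqref{r3}, conjugation by $\sigma_1^{\pm1}$ takes these generators into $W_2$. It fixes $\theta_k$ and $\theta_k^*$ for $k>2$. Shifting the indices gives the same conclusion for every $\sigma_j$.

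Put $a=\theta_1^*\theta_2$ and $a'=\theta_2^*\theta_1$. In $R_m$, equations \eqref{deltae}, \eqref{r2} and \eqref{r4} become
$$\delta e_1=a+a'+iN_1-iN_2-N_1N_2,$$
$$x_2=2\theta_1-i\theta_2+N_1\theta_2+2iN_2\theta_1,\qquad y_2=(N_1+i)\theta_2^*.$$
By induction, the linear part of $y_j$ is $i^{j-1}\theta_j^*$, and that of $x_j$ is $(-i)^{j-1}\theta_j$ plus a combination of the $\theta_k$ with $k<j$. This proves (1).

From the same formulas,
$$y_1x_1=N_1,\quad y_2x_2=2ia'+N_2,\quad y_1x_2=2N_1-ia+2iN_1N_2,\quad y_2x_1=ia'.$$
Therefore
$$\br{p_1,p_2}=(1+iN_1)(1-2a'+iN_2)-2iN_1-a+2N_1N_2+a'=1-\delta e_1.$$
Now \eqref{r3} says that $\sigma_1p_2\sigma_1^{-1}$ and $r_{p_2}p_1$ have the same odd coordinates. Both lie in $\mathbb S(R_m)$, so they are equal.

By definition $\sigma_j\psi_j\sigma_j^{-1}=\psi_{j+1}$. The element $\sigma_j$ commutes with $\psi_k$ for $k<j$, because they involve different indices. It commutes with $\psi_k$ for $k>j+1$, because then $\sigma_jT_k=T_k\sigma_{j+1}$. It follows that conjugation by $\sigma_1\cdots\sigma_{m-1}$ raises the indices of $\psi_j$ and $\sigma_j$ by one. This gives (2) for all $j$, and it also extends \eqref{r1} to $(\psi_{j+1}+A^4\psi_j)e_j=0$.
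\end{proof}

Let $\mu_1,\dots,\mu_m$ be the standard meridians in the horizontal plane at the top of the box. We place the base point on that side of the row of punctures for which $\sigma_j$ acts by $\mu_j\mapsto\mu_{j+1}$ and $\mu_{j+1}\mapsto\mu_{j+1}^{-1}\mu_j\mu_{j+1}$. By Proposition \ref{artin}, the colouring $\mu_j\mapsto r_{p_j}$ is equivariant for the braid group. Moreover, $B$-colourings of the punctured plane are the same as homomorphisms $R_m\to B$. (Braid actions at roots of unity are related to flat connections in a similar way in \cite{KR}. The space $\mathbb S$ also occurs in the degenerate Potts model of \cite{CJSSS}.)

\begin{definition}
A half twist $\alpha\sigma_j^{\pm1}\alpha^{-1}$, with $\alpha\in Br_m$, is {\bf monochromatic} for a colouring $\varphi$ of the punctured plane if $\varphi(\alpha(\mu_j))=\varphi(\alpha(\mu_{j+1}))$. In other words, the two ends of its arc have the same colour, compared along the arc.
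\end{definition}

Next we describe $\mathcal E_{2b}$ in coordinates adapted to the cups. For $1\leq j\leq b$ put
$$s_{2j-1}=\theta_{2j-1},\quad s_{2j}=\theta_{2j}^*,\quad d_{2j-1}=\theta_{2j-1}^*+q^{-1}\theta_{2j}^*,\quad d_{2j}=\theta_{2j}-q^{-1}\theta_{2j-1}.$$
These elements generate $W_{2b}$ and anticommute, except that $d_ks_k+s_kd_k=\delta$. Also $d_kv_b=0$. Let $\Lambda_b$ be the complex Grassmann algebra on $s_1,\dots,s_{2b}$. The map $u\mapsto uv_b$ identifies $\Lambda_b\otimes\C(A)$ with $\mathcal E_{2b}$. Under this identification $v_b=1$ and $d_k=\delta\,\partial/\partial s_k$.

Applying an operator to $v_b$ and reducing modulo $\delta$ gives the quotient map $R_{2b}\to R_{2b}/(d_1,\dots,d_{2b})=\Lambda_b$. Since $A^4\equiv-1$, the sliding relations \eqref{r1} show that its kernel contains every $\psi_{2j}-\psi_{2j-1}$. These elements generate the kernel, by Proposition \ref{artin}(1) and a dimension count. Thus homomorphisms $\Lambda_b\to B$ are the colourings of the plane in which $\mu_{2j-1}$ and $\mu_{2j}$ have the same colour for all $j$. For a proper ideal $P\subset\Lambda_b$, we call the colouring given by $\Lambda_b\to\Lambda_b/P$ {\bf tautological}, and we set
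$$\NN^n(P)=\sum_{a\in\Z,\ c\geq0,\ 2a+c\geq n}\delta^aP^c\otimes\OO\ \subset\ \mathcal E_{2b}.$$

\begin{lemma}\label{filtration}
\begin{enumerate}
\item Half twists that are monochromatic for the tautological $\Lambda_b/P$-colouring preserve $\NN^0(P)$.
\item If $P$ is generated by at most $2t$ odd elements, then $w_b(\NN^0(P))\subset\delta^{b-t}\OO$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Multiplication by $s_k$ preserves each $\NN^n$. By the Leibniz rule, $d_k$ maps $\delta^aP^c$ into $\delta^{a+1}P^{c-1}$ for $c\geq1$, so $d_k\NN^n\subset\NN^{n+1}$. Hence $W_{2b}$ preserves each $\NN^n$. The kernel $\widetilde P$ of $W_{2b}\to\Lambda_b/P$ is generated by $\delta$, the $d_k$ and $P$, so $\widetilde P\NN^n\subset\NN^{n+1}$.

Let $\alpha\sigma_j^{\pm1}\alpha^{-1}$ be monochromatic, and put $p=\alpha p_j\alpha^{-1}$ and $p'=\alpha p_{j+1}\alpha^{-1}$. The coordinates of $p-p'$ vanish in $\Lambda_b/P$. By Proposition \ref{artin}, in $R_{2b}$ we have
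$$\delta\,\alpha e_j\alpha^{-1}=1-\br{p,p'}=\tfrac12\br{p-p',p-p'}.$$
So $\delta\,\alpha e_j\alpha^{-1}$ lies in $\widetilde P^2+\delta W_{2b}$, and it maps $\NN^0$ into $\NN^2=\delta\NN^0$. Therefore $\alpha e_j\alpha^{-1}$ preserves $\NN^0$, and so does the half twist.

(2) Odd elements have square zero, so $P^{2t+1}=0$ and $\NN^0(P)\subset\delta^{-t}\Lambda_b\otimes\OO$. The values of $w_1$ on $1,s_1,s_2,s_1s_2$ are $\delta,0,0,-\delta$. Hence $w_b(\Lambda_b\otimes\OO)\subset\delta^b\OO$.
\end{proof}

\section{Colourings of Spanning Surfaces}

Throughout this section $L\subset S^3$ is a non-empty link and $F\subset D^4$ is a spanning surface for it. The {\bf top plane} of a plat is the horizontal plane just below its caps.

We first count the equations that a colouring must satisfy in order to extend over the complement of $F$. The argument is modelled on the usual bound for the number of relations in a deformation ring \cite{Ma}.

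\begin{lemma}\label{equations}
Let $L$ be the plat closure of $\beta\in Br_{2b}$. There are a proper ideal $P\subset\Lambda_b$, generated by at most $2(b-\chi(F))$ odd elements, and a $\Lambda_b/P$-colouring of $F$ that is tautological on the top plane.
\end{lemma}

\begin{proof}
Let $X$ be the exterior of $F$, and let $Y\subset X$ be a wedge of $b$ circles representing $\mu_1,\mu_3,\dots,\mu_{2b-1}$. The tautological colouring gives $\rho_0\colon\pi_1Y\to G(\Lambda_b)$. Call a proper ideal $P$ \emph{admissible} if $\rho_0$ modulo $P$ extends to a homomorphism $\rho\colon\pi_1X\to G(\Lambda_b/P)$. Such a $\rho$ is a colouring. Indeed, $F$ has no closed components, so every meridian is conjugate to some $\mu_{2j-1}^{\pm1}$. It is tautological on the top plane, because the caps give $\mu_{2j}=\mu_{2j-1}^{-1}$.

The maximal ideal $\mm$ is admissible, by the mod $2$ linking number $\varepsilon\colon\pi_1X\to\{\pm1\}$. Choose a minimal admissible $P$ together with $\rho$, and put $J=P/\mm P$. Every parity-graded subspace $J'\subset J$ is an ideal of $\Lambda_b/\mm P$. Write $B_{J'}$ for the quotient. By minimality:
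\begin{center}
$(*)$\quad if $\rho$ has a lift to $G(B_{J'})$ that agrees with $\rho_0$ on $\pi_1Y$, then $J'=J$.
\end{center}

\emph{The space $J$ is purely odd.} The map $\rho$ factors through the quotient $\Pi$ of $\pi_1X$ by the squares of the meridians. Let $\Sigma$ be the double cover of $D^4$ branched along $F$. Then $\pi_1\Sigma$ is the kernel of $\varepsilon\colon\Pi\to\{\pm1\}$. By transfer and Hopf's theorem,
$$H^2(\Pi;\C)=H^2(\pi_1\Sigma;\C)^{\Z/2}\subset H^2(\Sigma;\C)^{\Z/2}=H^2(D^4;\C)=0.$$
Take $J'=J_1$. By Lemma \ref{small}, $G(B_{J'})$ is a central extension of $G(\Lambda_b/P)$ by a complex vector space. So $\rho$ lifts to a homomorphism on $\Pi$. The values of this lift and of $\rho_0$ on $\mu_{2j-1}$ are involutions that differ by an element of a torsion-free central subgroup, so they coincide. By $(*)$, $J=J_1$.

\emph{The dimension of $J$.} With $\Z/2$ coefficients, the Thom isomorphism gives $H_k(X)\cong H_{k-1}(F)$ for $k=1,2$. The map $H_1(Y)\to H_1(X)$ is onto and $H_2(F)=0$. Hence
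$$\dim H_2(X,Y;\Z/2)=\dim H_1(F;\Z/2)+b-\dim H_0(F;\Z/2)=b-\chi(F).$$
The local system $\Z_\varepsilon$ is trivial modulo $2$, so $\dim H^2(X,Y;\C_\varepsilon)\leq b-\chi(F)$ by universal coefficients.

By Lemma \ref{small}, the obstruction to lifting $\rho$ to $G(\Lambda_b/\mm P)$, extending $\rho_0$, lies in
$$H^2(X,Y;\C_\varepsilon)\otimes\C^2\otimes J.$$
Its coordinates span a subspace $J'\subset J$ of dimension at most $2(b-\chi(F))$. By naturality the obstruction vanishes over $B_{J'}$, so $J'=J$ by $(*)$. Nakayama's lemma finishes the proof.
\end{proof}

The topology of $F$ has now been used in full. We may therefore replace $F$ by a smooth surface of any genus, provided that it carries the colouring.

\begin{lemma}\label{smooth}
There is a compact smooth proper surface $F'\subset D^4$ with $\partial F'=L$, possibly with closed components, such that every colouring of $F$ induces a colouring of $F'$ with the same restriction to $L$.
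\end{lemma}

\begin{proof}
After adding an exterior collar, we may assume that $F$ is a smooth product near $S^3$. By Theorem \ref{top}(2) it has an open tubular neighbourhood $\nu\colon E\to F$ that is a smooth product near $S^3$. The open set $E\subset D^4$ is a smooth manifold. So the vector bundle $\nu^*E$ over $E$ has a smooth structure, which we take to be the evident one near $S^3$.

The section $s(e)=e$ of $\nu^*E$ vanishes exactly on $F$. Approximate it by a continuous section $s'$ that is smooth and transverse to zero near its zero set $F'$, and that equals $s$ near $S^3$ and outside a compact neighbourhood of $F$. Regard $s'$ as a map $E\to E$ and extend it by the identity. This gives a map $D^4\setminus F'\to D^4\setminus F$ that is the identity on $S^3\setminus L$. By transversality it sends each meridian of $F'$ to a loop freely homotopic to a meridian of $F$. We pull colourings back along this map.
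\end{proof}

In the next two lemmas, tangles lie in the lower half-space and are considered up to isotopy fixing their ends. Isotopic tangles have the same vector up to a power of $-A^3$.

\begin{lemma}\label{unlink}
Suppose that the plat closure of $\alpha\in Br_{2n}$ is an unlink. Let $\varphi$ be the restriction to the top plane of a colouring of it. Then $\alpha\mathcal C_n=\tau\mathcal C_n$, where $\tau$ is a product of $\varphi$-monochromatic half twists.
\end{lemma}

\begin{proof}
By Theorem \ref{top}(1), the bridge decomposition is equivalent to that of the plat closure of $\alpha_0=\prod_{j\in I}\sigma_{2j}$, for some $I\subset\{1,\dots,n-1\}$. We may assume that the equivalence fixes a neighbourhood of the point at infinity. It then restricts on the top plane to a braid $h$ with $h\mathcal C_n=\mathcal C_n$ and $h\alpha_0\mathcal C_n=\alpha\mathcal C_n$. Hence $\alpha\mathcal C_n=h\alpha_0h^{-1}\mathcal C_n$.

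The components of the closure of $\alpha_0$ are unknots separated by vertical planes. So in its group $\mu_{2j+1}=\mu_{2j}^{\pm1}$ for $j\in I$. Since $\varphi\circ h$ is the restriction of a colouring of this closure, each $h\sigma_{2j}h^{-1}$ with $j\in I$ is monochromatic for $\varphi$.
\end{proof}

We write $\beta\otimes\beta'$ for two braids placed side by side. The position of the bands in the next proof is a variant of the banded bridge splittings of \cite{MZ}.

\begin{lemma}\label{normal}
Let $F'\subset D^4$ be a compact smooth proper surface with $\partial F'=L$. There are a presentation of $L$ as the plat closure of some $\beta\in Br_{2b}$, and an integer $k\geq0$, with the following property. For every $B$-colouring of $F'$, the homomorphism $\Lambda_b\to B$ induced on the top plane extends to a homomorphism $\varphi\colon\Lambda_{b+k}\to B$ such that
$$(\beta\otimes1)\,\mathcal C_{b+k}=\tau\,\mathcal C_{b+k},$$
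where $\tau$ is a product of $\varphi$-monochromatic half twists.
\end{lemma}

\begin{proof}
Isotope $F'$ so that the radial function has all its saddles on one level, with the minima below it and the maxima above it \cite{KSS}. Just above that level we see a split union $L\sqcup U$, where $U$ is an unlink, possibly empty. Just below it we see an unlink $U'$, obtained from $L\sqcup U$ by surgery on disjoint bands.

Project the saddle level generically to a horizontal plane $H$. Put $L$ on the left of a line, and put $U$, with the discs that cap it, on the right. We adjust the bands in three steps.
\begin{enumerate}
\item Add curls to the cores until each band has $0$ or $1$ half twists relative to $H$.
\item Remove all crossings between cores. To do so, take the first such crossing along a core and push the other strand along that core and off its end. This creates crossings only between cores and the link, and it changes neither the link nor the twisting. The cores can now be placed disjointly in $H$.
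\item Without changing its projection, put $L\sqcup U$ in bridge position with respect to $H$. Its overpasses go above $H$ and its underpasses below, and it meets $H$ at the ends of all the cores. By adding small bridges we can choose at each end whether the link passes through $H$ upwards or downwards. The two choices differ by a half twist of the band. So we can arrange that each band differs from the vertical band along its core by exactly one half twist.
\end{enumerate}

Apply a homeomorphism of $H$, supported away from the dividing line, so that the upper tangle becomes a row of caps. The lower tangle is then $(\beta\otimes\beta')\mathcal C_{b+k}$, where the plat closures of $\beta$ and $\beta'$ are $L$ and $U$. Surgery on a band inserts a half twist along its core. Thus $U'$ is the plat closure of $\tau_1(\beta\otimes\beta')$, where $\tau_1$ is a product of half twists along disjoint arcs.

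A colouring of $F'$ gives colourings of $L\sqcup U$ and of $U'$ that agree outside small balls around the bands. Let $\varphi$ be their common restriction to a plane just above $H$. Because of the caps, $\varphi$ is a homomorphism on $\Lambda_{b+k}$. On the first $2b$ punctures it agrees with the colouring of $L=\partial F'$.

Suppose that the strands entering one of the balls from above have colours $p$ and $p'$. They leave it with colours $(p,p')$ in $L\sqcup U$, and with colours $(p',r_{p'}p)$ or $(r_pp',p)$ in $U'$. Hence $p=p'$, and the factors of $\tau_1$ are monochromatic.

Lemma \ref{unlink}, applied to $U$ and to $U'$, gives products $\tau_2$ and $\tau_3$ of monochromatic half twists with
$$(\beta\otimes\beta')\mathcal C_{b+k}=\tau_2(\beta\otimes1)\mathcal C_{b+k},\qquad\tau_1(\beta\otimes\beta')\mathcal C_{b+k}=\tau_3\mathcal C_{b+k}.$$
Take $\tau=\tau_2^{-1}\tau_1^{-1}\tau_3$.
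\end{proof}

\section{Extension of Theorem \ref{ribbon} to Locally Flat Surfaces}

We can now state and prove the main result.

\begin{theorem}\label{main}
Let $g\geq0$ and let $F\subset V_g$ be a spanning surface.
\begin{enumerate}
\item If $\partial F=L$, then $\ord\br L\geq\chi(F)$.
\item If $\partial F$ is the odd sublink of a coloured graph $\Gamma\subset M_g$ with $r$ red vertices, then $\ord\br\Gamma\geq\chi(F)-\frac r2$.
\end{enumerate}
\end{theorem}

\begin{proof}
We prove (1) for $g=0$, then for all $g$, and then deduce (2).

\emph{Part (1) for $g=0$.} We may assume that $L$ is not empty. Take $F'$ from Lemma \ref{smooth}, then $\beta$ and $k$ from Lemma \ref{normal}, and then the ideal $P$ and the colouring of $F$ from Lemma \ref{equations}. The induced colouring of $F'$ gives a homomorphism $\varphi\colon\Lambda_{b+k}\to\Lambda_b/P$ that extends the quotient map. Let $P'$ be its kernel. Since $v_{b+k}=1$ lies in $\NN^0(P')$, Lemmas \ref{normal} and \ref{filtration}(1) give
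$$(\beta\otimes1)v_{b+k}\in\NN^0(P').$$

The braid $\beta\otimes1$ involves only the first $2b$ indices. So the left side is the element $\beta v_b$ of $\Lambda_b\otimes\C(A)\subset\Lambda_{b+k}\otimes\C(A)$. Lift $\varphi$ to a retraction $\Lambda_{b+k}\to\Lambda_b$ by choosing odd lifts of the images of the last $2k$ generators. This retraction fixes $\beta v_b$ and maps $P'$ into $P$. Therefore $\beta v_b\in\NN^0(P)$. Lemma \ref{filtration}(2), with $t=b-\chi(F)$, now gives $w_b(\beta v_b)\in\delta^{\chi(F)}\OO$.

\emph{Part (1) for $g>0$.} Regard $V_g$ as the exterior in $D^4$ of $g$ standard discs bounded by an unlink $o_1\cup\dots\cup o_g$. Then $M_g$ is $0$-surgery on this unlink. After an isotopy $L$ misses the surgery solid tori, and $F$ is a spanning surface in $D^4$. It is disjoint from parallel copies of the standard discs. So the union of $L$ with $l_j$ parallel copies of each $o_j$ bounds a spanning surface of Euler characteristic $\chi(F)+\sum l_j$. By the case $g=0$,
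\begin{equation}\label{parallel}
\ord\big\langle L\cup(o_1/\delta)^{l_1}\cup\dots\cup(o_g/\delta)^{l_g}\big\rangle_{S^3}\geq\chi(F).
\end{equation}

Let $D_j\subset S^3$ be disjoint discs bounded by the $o_j$. Since $L$ bounds in $V_g$, it meets each $D_j$ in an even number of points, say at most $2n$. Put
$$Q(z)=\prod_{j=1}^n\frac{z/\delta-\lambda_j/\delta}{1-\lambda_j/\delta}.$$
The denominators are units of $\OO$, so $Q$ is a polynomial in $z/\delta$ over $\OO$. Consider the skein $L'=L\cup Q(o_1)\cup\dots\cup Q(o_g)$. In $M_g$, each parallel copy of $o_j$ slides over the surgery disc to a trivial circle. As $Q(\delta)=1$, we get $\br L_{M_g}=\br{L'}_{M_g}$.

By Theorem \ref{tl}(2), the factors of $Q$ successively remove all through strands from the box around $D_j$. Thus $L'$ is a combination of links in the complement of neighbourhoods of the $D_j$. This complement is a punctured $3$-sphere contained in both $M_g$ and $S^3$, so $\br{L'}_{M_g}=\br{L'}_{S^3}$. Now apply \eqref{parallel}.

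\emph{Part (2).} Give $e_j$ weight $1$ if $j$ is odd and weight $-1$ if $j$ is even. The coefficient $\Delta_{n-1}/\Delta_n$ has order $-1$ for odd $n$ and order $1$ for even $n$. By Theorem \ref{tl}(1) and induction, $f_n$ is a combination $\sum a_uu$ of words $u$ in the $e_j$ with
\begin{equation}\label{weight}
\ord a_u+\operatorname{wt}(u)\geq0.
\end{equation}

The skein of $\Gamma$ is drawn on the surface that frames $\Gamma$, with one idempotent on each edge. Shade its regions alternately, as follows. At a vertex, an outer corner is shaded exactly when it lies between two odd edges. Along an edge of colour $n$, the shaded strips lie between strands $1$ and $2$, between strands $3$ and $4$, and so on. If $n$ is odd, the outer strip beyond strand $n$ is shaded too. The two ends of an odd edge may require this strip to be on opposite sides. In that case we give the edge a half twist, which changes the bracket by a unit, by Theorem \ref{tl}(1).

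Replace the idempotents by words, and let $u$ denote the resulting choice of words. We obtain a link $L_u$ and a shaded surface $Z_u\subset M_g$. The boundary of $Z_u$ consists of $L_u$ and of the outer rims of the outer strips, which form a copy of the odd sublink.

We compute $\chi(Z_u)$. At a vertex, every region joins two edges, except the central region, which joins three. The three numbers of strands passing between pairs of edges are $\frac{a+b-c}2$, $\frac{b+c-a}2$ and $\frac{c+a-b}2$. Counting from an unshaded corner shows that the central region is shaded exactly when the vertex is red. So $\chi(Z_u)=-r/2$ when all the words are empty. A letter $e_j$ with $j$ odd cuts a shaded strip, and one with $j$ even joins two shaded strips. Hence $\chi(Z_u)=\operatorname{wt}(u)-r/2$ in general.

Glue $F$ to $Z_u$ along the odd sublink, and extend $L_u$ across an exterior collar of $V_g$. The result is a spanning surface for $L_u$. By part (1), $\ord\br{L_u}\geq\chi(F)+\operatorname{wt}(u)-r/2$. Together with \eqref{weight}, this proves (2).
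\end{proof}

\begin{corollary}\label{genus}
Suppose that the $n$ components of a link $L\subset M_g$ bound disjoint, orientable, locally flat surfaces in $V_g$, of total genus $h$. Then $2h\geq n-\ord\br L$. In particular, if the bracket of a knot has a pole of order $l$ at $A=e^{-\pi i/4}$, then its topological slice genus is at least $(l+1)/2$.
\end{corollary}

\begin{remark}
Theorem \ref{main}(1) is sharp for every $g$. Let $F$ be a connected orientable surface with non-empty boundary and $\chi(F)=1-g$. Then $F\times D^2\cong V_g$, and the link $\partial F\times\{0\}$ has $\ord\br{\partial F}=\chi(F)$ \cite[Section 1]{CM}.
\end{remark}

The bound is also effective in $S^3$. Replace each component of the Hopf link by $m$ untwisted parallel copies, and then replace each copy by its untwisted Bing double. Call the resulting $4m$-component link $L_m$.

\begin{proposition}\label{example}
We have $\ord\br{L_m}=2m$. The least total genus of disjoint orientable surfaces in $D^4$ bounded by the components of $L_m$ is $m$, in both the smooth and the locally flat category.
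\end{proposition}

\begin{proof}
Let $z$ be the core of the solid torus, and let $\mathcal H$ be the bilinear form that the Hopf link defines on polynomials in $z$. The Bing pattern meets a meridional disc twice, and it becomes a two-component unlink when the solid torus is unknotted. So its skein is $\varrho=cz^2+(1-c)\delta^2$ for some $c\in\Z[A^{\pm1}]$. The Borromean rings have bracket
$$\mathcal H(\varrho,z)=c\delta(A^4+A^{-4})^2+(1-c)\delta^3.$$
Their determinant is non-zero, so this has order $1$. Hence $c$ is a unit of $\OO$.

The closure of $f_{2j}$ occurs in $z^{2a}$ with multiplicity $\frac{2j+1}{2a+1}\binom{2a+1}{a-j}$. By Theorem \ref{tl}(2),
$$\mathcal H(z^{2a},z^{2b})=\sum_{j=0}^a\frac{2j+1}{2a+1}\binom{2a+1}{a-j}\Delta_{2j}\lambda_j^{2b}.$$
By symmetry, this has order at least $2\max(a,b)$. Consider the expansion of $\br{L_m}=\mathcal H(\varrho^m,\varrho^m)$. The term with $z^{2a}$ and $z^{2b}$ has order at least $4m-2\min(a,b)$, which exceeds $2m$ unless $a=b=m$. Modulo $\delta$,
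$$\delta^{-2m}\mathcal H(z^{2m},z^{2m})\equiv\frac1{2m+1}\sum_{j=0}^m(-1)^j\binom{2m+1}{m-j}(2j+1)^{2m+1}=(-4)^m(2m)!.$$
The last equality holds because the sum is $(-1)^m/2$ times the $(2m+1)$-st difference of $x^{2m+1}$ with step $2$. So $\ord\br{L_m}=2m$, and Corollary \ref{genus} gives $h\geq m$.

Conversely, a Bing double bounds a disc and a disjoint punctured torus in a collar of its own solid torus. Use these surfaces for the $m$ Bing doubles around one component of the Hopf link. The remaining components form an unlink, which we cap with discs deeper in $D^4$.
\end{proof}

\begin{remark}
The components of the Hopf link bound disjoint $0$-framed discs in $D^4\#(S^2\times S^2)$. The Bing pattern is an unlink of winding number zero. So the components of $L_m$ bound disjoint null-homologous discs in $D^4\#(S^2\times S^2)$. For such a link, the expression $|\sigma(\omega)|+|\eta(\omega)-4m+1|$ in the multivariable signature and nullity is at most $2$ at all the points $\omega$ used in the Murasugi--Tristram inequality \cite{CN}. That inequality therefore gives at best $h\geq1$ for $L_m$.
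\end{remark}

\section{Future Directions}

Lemma \ref{equations} uses only the mod $2$ homology of the ambient $4$-manifold. The standard ball is needed for the normal form in Lemma \ref{normal}. This suggests the following statement, which we have not proved.

\begin{conjecture}
Let $V$ be a $\Z/2$-homology $4$-ball with boundary $S^3$. If a link $L$ bounds a locally flat surface $F\subset V$ without closed components, then $\ord\br L\geq\chi(F)$.
\end{conjecture}

It would also be interesting to find a version of Theorem \ref{main} inside the skein module of an arbitrary $3$-manifold $M$, for surfaces in $M\times I$. The connected sums of handlebodies in \cite{BP} are a natural first case.

\end{document}
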